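\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bull}{_{\bullet}}

\begin{document}

\title[Saturation for towers of Grassmannians]{Saturation and Horn inequalities for towers of Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A tower is a configuration of subspaces of $\C^n$ built by repeatedly inserting a new subspace between two earlier ones. Products of flag varieties are towers, and so are trees of flags with bounded relative positions. We prove that the saturation theorem of Knutson and Tao holds on every tower, that the existence of invariants is governed by Horn inequalities, and that the number of invariants factors when such an inequality is an equality. We also decide the existence of invariants in deterministic polynomial time. The algorithm extends to the saturated problem on trees of symplectic and orthogonal flags.
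\end{abstract}

\maketitle

\section{Introduction}

Many multiplicities in Schubert calculus and representation theory count invariants of a configuration of subspaces. Let $V=\C^n$, let $Y$ be a projective variety parametrizing tuples $(F_j)$ of subspaces of $V$ with prescribed inclusions, and let $L$ be a product of the line bundles $\det F_j^*$. Set
\begin{equation}\label{eq_c}
c=\dim H^0(Y,L)^{SL(V)}.
\end{equation}
We would like to know when $c\neq0$, and how to reduce the computation of $c$ to smaller cases.

If $Y$ is a product of three flag varieties, then $c$ is a Littlewood--Richardson number. By Klyachko~\cite{Kly} and the saturation theorem of Knutson and Tao~\cite{KT}, it is nonzero exactly when Horn's inequalities hold. Derksen and Weyman~\cite{DW00} proved saturation for all acyclic quivers without relations, using work of Schofield~\cite{Sch}, and Belkale~\cite{Be} gave a geometric proof for flags. Saturation for the even spin groups was obtained recently in~\cite{OAI}. Richmond~\cite{Ri} extended Horn's criterion, together with a product formula, to those Schubert problems on partial flag varieties which are Levi-movable in the sense of Belkale and Kumar~\cite{BK}.

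These results concern independent general flags. Beyond the Levi-movable case one meets flags in special relative position, and for special configurations saturation can fail~\cite{Ch}. Kushwaha, Raghavan and Viswanath~\cite{KRV} proved it for three flags, two of which are in a relative position subject to a pattern avoidance condition. In this paper we allow any number of special positions, without restriction on the permutations and with arbitrary branching.

\subsection{Saturation and Horn inequalities}

\begin{definition}\label{def_tower}
A \textbf{tower} is a list of pairs $(p_j,q_j)$, $2\le j\le t$, with $0\le p_j,q_j<j$, such that $p_j\preceq q_j$ in the preorder generated by $0\preceq1$ and by $p_l\preceq l\preceq q_l$ for $l<j$. Given integers $d=(d_0,\ldots,d_t)$ with $d_0=0$, $d_1=n$ and $d_{p_j}\le d_j\le d_{q_j}$, define
$$Y(d):=\{(F_0,\ldots,F_t)\ |\ F_j\subseteq V,\ \dim F_j=d_j,\ F_{p_j}\subseteq F_j\subseteq F_{q_j}\}.$$
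\end{definition}

Thus $F_0=0$, $F_1=V$, and $Y(d)$ is an iterated Grassmann bundle. The underlying ordered sets are the dismantlable lattices, which are the finite lattices containing no crown~\cite{KR}. For example, take a finite tree with edges labelled by $1,\ldots,n-1$. Place a complete flag at each vertex, and require the flags at the ends of an edge labelled $a$ to agree except in dimension $a$. We call the resulting tower a \emph{Bott--Samelson tree}.

Let $\lambda=(\lambda_j)$ be nonnegative integers such that $\sum_j\lambda_jd_j=mn$ for an integer $m$. This divisibility is necessary for \eqref{eq_c} to be nonzero. Define
$$L_\lambda:=(\det V)^{m}\otimes\bigotimes_j(\det F_j^*)^{\lambda_j},\qquad c(d,\lambda):=\dim H^0(Y(d),L_\lambda)^{GL(V)}.$$
The \emph{position} of a subspace $K\subseteq V$ at a point $(F_j)$ is the vector $k=(\dim F_j\cap K)_j$. In particular $k_1=\dim K$. We call $k$ \emph{generic} if a general point of $Y(d)$ has a subspace in position $k$, and \emph{rigid} if it has exactly one. On a product of flag varieties, these conditions say that a product of Schubert classes in a Grassmannian is nonzero, respectively is the class of a point.

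\begin{thm}\label{Thm_sat}
For every tower and all $d,\lambda$ as above, the following are equivalent:
\begin{enumerate}
\item[(i)] $c(d,\lambda)\neq0$.
\item[(ii)] $c(d,N\lambda)\neq0$ for some $N\ge1$.
\item[(iii)] Every generic position $k$ satisfies
\begin{equation}\label{eq_horn}\sum_j\lambda_jk_j\le mk_1.\end{equation}
\item[(iv)] Every rigid position $k$ satisfies \eqref{eq_horn}.
\end{enumerate}
\end{thm}

The equivalence of $(ii)$, $(iii)$ and $(iv)$ is standard geometric invariant theory. The content of the theorem is that they imply $(i)$.

Here is the case of a star-shaped tree. Let $B\subseteq SL_n$ be the upper triangular subgroup. Let $V_w(\eta)$ be the Demazure module generated by the vector of weight $w\eta$ in the irreducible module of highest weight $\eta$.

\begin{cor}\label{Cor_Dem}
Let $w_1,\ldots,w_s\in S_n$, and let $\nu,\eta_1,\ldots,\eta_s$ be dominant weights whose sum lies in the root lattice. If
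$$\Hom_B\big(\C_{N\nu}\otimes V_{w_1}(N\eta_1)\otimes\cdots\otimes V_{w_s}(N\eta_s),\ \C\big)$$
is nonzero for some $N\ge1$, then it is nonzero for $N=1$.
\end{cor}

For $s=2$ and $w_1=w_2$ the longest element, this is the Knutson--Tao theorem, which is not used in the proof.

We deduce Theorem \ref{Thm_sat} from an exact formula for the rank of a linear map. Fix a flag $0=W_0\subseteq W_1\subseteq\cdots\subseteq W_r=W$ in a second vector space, put $\mu_i=\dim W_i/W_{i-1}$, and fix integers $\lambda_{ji}\ge0$. For $y=(F_j)\in Y(d)$ and $a=(a_{ji})\in A:=\bigoplus_{j,i}\Hom(\C^{\lambda_{ji}},W_i)$, define
$$M(y,a):\bigoplus_{j,i}F_j\otimes\C^{\lambda_{ji}}\longrightarrow V\otimes W,\qquad v\otimes u\mapsto v\otimes a_{ji}(u).$$
By a \emph{chain} we mean a sequence $K\bull=(K_1\supseteq\cdots\supseteq K_r)$ of subspaces of $V$. Set
\begin{equation}\label{eq_f}
f_y(K\bull):=\sum_{j,i}\lambda_{ji}\dim(F_j\cap K_i)-\sum_i\mu_i\dim K_i,
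\end{equation}
and let $\delta(y)$ be the maximum of $f_y$ over all chains.

\begin{thm}\label{Thm_rank}
For general $(y,a)\in Y(d)\times A$, we have $\dim\ker M(y,a)=\delta(y)$.
\end{thm}

In other words, at a general point of a tower the commutative and noncommutative ranks of $M(y,\cdot)$ agree. For quivers without relations the corresponding statement is due to Schofield~\cite{Sch} and Crawley-Boevey~\cite{CB}. Their arguments use that path algebras are hereditary, which fails here. Our proof instead stratifies the variety of cokernel vectors into smooth pieces and tensors one point with $\C^N$. The tangent space of the new stratum is stable under $GL_N$, and this forces it to be large.

The flag on $W$ allows Theorem \ref{Thm_rank} to reach Schubert problems which are not Levi-movable. Let $\sigma_w$ be the Schubert class of codimension $\ell(w)$ on the complete flag variety, and let $D_j(w)\subseteq V$ be the span of the $e_i$ with $i<j$ and $w(i)>w(j)$.

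\begin{cor}\label{Cor_Schub}
Let $w_1,\ldots,w_s\in S_n$ with $\sum_h\ell(w_h)=\binom n2$. Then $\prod_h\sigma_{w_h}\neq0$ if and only if, for general $b_1,\ldots,b_s\in B$, all subspaces $U_2\subseteq\cdots\subseteq U_n$ of $V$ satisfy
$$\sum_{h=1}^s\sum_{j=2}^n\dim\big(b_hD_j(w_h)\cap U_j\big)\le\sum_{j=2}^n\dim U_j.$$
\end{cor}

Partial flag varieties are included, by adding the longest element of the Levi subgroup to the list. The proof uses a theorem of Watanabe~\cite{Wa15,Wa16}, and it separates the left and right actions of $B$ on triangular matrices, as is also done in~\cite{Rule}. Rules for the value of a Schubert coefficient are given in~\cite{Rule} and by Hodges and Yin~\cite{HY}.

\subsection{Computing multiplicities}
When a rigid inequality is an equality, the multiplicity splits into multiplicities for the same tower in smaller dimensions.

\begin{thm}\label{Thm_fact}
Let $k$ be a rigid position with $0<k_1<n$ and $\sum_j\lambda_jk_j=mk_1$. Then
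$$c(d,\lambda)=c(k,\lambda)\cdot c(d-k,\lambda).$$
\end{thm}

For Littlewood--Richardson numbers this is the factorization of King, Tollu and Toumazet~\cite{KTT} and of Derksen and Weyman~\cite{DW11}. See also Roth~\cite{Ro}.

Our last result does not require a list of inequalities. Bott--Samelson trees make sense for any semisimple group $G$: the edges are labelled by simple roots, and adjacent Borel subgroups must lie in a common minimal parabolic of that type. A dominant weight at each vertex defines a line bundle $L$.

\begin{thm}\label{Thm_alg}
With all integers written in unary, the following can be done in deterministic polynomial time:
\begin{enumerate}
\item[(i)] Computing the number in Theorem \ref{Thm_rank}, and hence deciding the conditions of Theorem \ref{Thm_sat} and Corollary \ref{Cor_Schub}.
\item[(ii)] Deciding whether $H^0(Y,L^N)^G\neq0$ for some $N\ge1$, where $Y$ is a Bott--Samelson tree for a symplectic or spin group $G$ whose rank is part of the input.
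\end{enumerate}
\end{thm}

For comparison, Pak and Robichaux~\cite{PR} decide the vanishing of Schubert coefficients in all classical types in randomized polynomial time.

We leave two problems unsolved. First, we have no recursive description of the rigid positions, so Theorem \ref{Thm_sat} is not a closed Horn recursion. Second, we prove saturation only in type A. In particular, Theorem \ref{Thm_alg}$(ii)$ does not decide the vanishing of Schubert coefficients in the other types.

\section{Preliminaries on towers}

Write $Y=Y(d)$. This variety is smooth, irreducible and projective. The inclusions in Definition \ref{def_tower} define it scheme-theoretically in a product of Grassmannians. Hence $T_yY$ is the space of tuples
\begin{equation}\label{eq_tangent}
(\phi_j)\in\bigoplus_j\Hom(F_j,V/F_j)
\end{equation}
such that, for each defining inclusion $F_j\subseteq F_l$, the maps $\phi_j$ and $\phi_l$ induce the same map $F_j\to V/F_l$.

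\subsection{Positions of chains}
The position of a chain $K\bull$ at $y$ is the array $\tau=(\dim F_j\cap K_i)_{j,i}$. Let $Y_\tau(K\bull)\subseteq Y$ be the set of points at which $K\bull$ has position $\tau$, and let $\Sigma_\tau$ be the set of all pairs $(y,K\bull)$ of position $\tau$. These sets are locally closed, and we give them the reduced structure.

\begin{lemma}\label{Lemma_smooth}
When nonempty, $Y_\tau(K\bull)$ and $\Sigma_\tau$ are smooth and irreducible.
\end{lemma}

\begin{proof}
We insert the subspaces one at a time. Suppose that the conditions on $F_0,\ldots,F_{j-1}$ define a smooth irreducible variety $S$, and write $p=p_j$, $q=q_j$. The spaces $F_p\cap K_i$ and $F_q\cap K_i$ have constant dimension on $S$. Therefore the spaces
$$\bar K_i:=\big((F_q\cap K_i)+F_p\big)/F_p$$
form a flag of subbundles of $F_q/F_p$. If $F_p\subseteq F_j\subseteq F_q$, the modular law gives
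$$\dim(F_j\cap K_i)=\dim(F_p\cap K_i)+\dim\big((F_j/F_p)\cap\bar K_i\big).$$
So the conditions on $F_j$ define a locally trivial bundle over $S$, whose fiber is an orbit of a parabolic subgroup in a Grassmannian. This proves the claim for $Y_\tau(K\bull)$. The variety $\Sigma_\tau$ is a homogeneous bundle over a partial flag variety with fiber $Y_\tau(K\bull)$.
\end{proof}

\begin{lemma}\label{Lemma_min}
The function $\delta$ is upper semicontinuous on $Y$. For each $y$, there is a chain maximizing $f_y$ which is contained in every other maximizing chain.
\end{lemma}

\begin{proof}
For any integer $e$, the pairs with $f_y(K\bull)\ge e$ form a closed set, whose projection to $Y$ is closed. For the second claim, termwise sums and intersections satisfy
$$f_y(K\bull\cap K'\bull)+f_y(K\bull+K'\bull)\ge f_y(K\bull)+f_y(K'\bull).$$
Thus the maximizing chains are closed under intersection.
\end{proof}

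We call this chain the \emph{smallest maximizer}.

\subsection{Noncommutative rank}
Let $\cM$ be a linear space of maps between two vector spaces of dimension at most $e$. Define $\delta(\cM):=\max_S(\dim S-\dim\cM S)$, where $S$ ranges over the subspaces of the source and $\cM S$ is the span of the images of $S$. We use the following results of Derksen and Makam~\cite{DM} and of Ivanyos, Qiao and Subrahmanyam~\cite{IQS}.

\begin{prop}\label{Prop_nc}
Every element of $\cM\otimes\End(\C^N)$ has a kernel of dimension at least $N\delta(\cM)$. If $N\ge e$, equality holds for a general element. Given rational matrices spanning $\cM$, the number $\delta(\cM)$ can be computed in deterministic polynomial time.
\end{prop}

\begin{lemma}\label{Lemma_delta}
For $\cM_y:=\{M(y,a)\ |\ a\in A\}$, we have $\delta(\cM_y)=\delta(y)$.
\end{lemma}

\begin{proof}
A chain $K\bull$ gives the subspace $S(K\bull)=\bigoplus(F_j\cap K_i)\otimes\C^{\lambda_{ji}}$ of the source. Its images lie in $\sum_iK_i\otimes W_i$, which has dimension $\sum_i\mu_i\dim K_i$. Hence $\delta(\cM_y)\ge\delta(y)$.

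Conversely, given $S$, let $S_{ji}\subseteq F_j$ be the smallest subspaces such that $S\subseteq\bigoplus S_{ji}\otimes\C^{\lambda_{ji}}$, and put $K_i=\sum_j\sum_{l\ge i}S_{jl}$. Then $S\subseteq S(K\bull)$. Since the $a_{ji}$ are arbitrary,
$$\cM_yS=\sum_{j,i}S_{ji}\otimes W_i=\sum_iK_i\otimes W_i.$$
Thus $\dim S-\dim\cM_yS\le f_y(K\bull)$.
\end{proof}

\section{Tangent spaces and saturation}

Regard elements of $(V\otimes W)^*$ as bilinear forms. Put $X:=Y\times A\times(V\otimes W)^*$ and
$$Z:=\{(y,a,\Phi)\in X\ |\ \Phi(F_j,\operatorname{im}a_{ji})=0\ \ \forall\ j,i\}.$$
The fiber of $Z$ over $(y,a)$ is the dual of $\coker M(y,a)$. Each form $\Phi$ defines a chain
$$K_i(\Phi):=\{v\in V\ |\ \Phi(v,W_i)=0\}.$$
Let $Z_\tau\subseteq Z$ be the reduced, locally closed subvariety on which this chain has position $\tau$ at $y$.

\begin{lemma}\label{Lemma_Z}
Each $Z_\tau$ is smooth.
\end{lemma}

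\begin{proof}
Let $P\subseteq GL(W)$ be the stabilizer of $W\bull$. The numbers $\tau_{1i}=\dim K_i(\Phi)$ determine the rank on each $W_i$ of the map $\Phi:W\to V^*$. They therefore determine the $P$-orbit of its kernel, and so the forms with these invariants make up a single orbit of $GL(V)\times P$. The variety $Z_\tau$ is a homogeneous bundle over this orbit, so we may fix $\Phi$.

For $y\in Y_\tau(K\bull(\Phi))$, the restriction of $\Phi$ to $F_j\times W_i$ has constant rank $d_j-\tau_{ji}$. Hence the annihilator of $F_j$ in $W_i$ has constant dimension, and the allowed $a$ form a vector bundle over $Y_\tau(K\bull(\Phi))$. Now apply Lemma \ref{Lemma_smooth}.
\end{proof}

Fix $N\ge1$ and let $E=\C^N$. Keeping the same tower, replace
$$V,\quad d,\quad W_i,\quad \C^{\lambda_{ji}}\qquad\mbox{by}\qquad V\otimes E,\quad Nd,\quad W_i\otimes E^*,\quad \C^{\lambda_{ji}}\otimes E^*.$$
We denote the resulting objects by $Y',A',X',Z'$ and $M'$. The group $GL(E)$ acts on $X'$ and preserves each stratum of $Z'$.

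\begin{prop}\label{Prop_inflate}
Let $h$ be the dimension of $\coker M(y,a)$ for general $(y,a)$. Then $\dim\coker M'(y',a')\ge N^2h$ for every $(y',a')\in Y'\times A'$.
\end{prop}

\begin{proof}
Over a dense open subset of $Y\times A$, the variety $Z$ is a vector bundle of rank $h$. Some stratum $Z_\tau$ contains a nonempty open subset of this bundle. Choose a point $z=(y,a,\Phi)$ in that subset. Then
\begin{equation}\label{eq_diff}
T_zZ_\tau\longrightarrow T_{(y,a)}(Y\times A)
\end{equation}
is surjective, with kernel of dimension $h$.

Let $z'=((F_j\otimes E),\,a\otimes1,\,\Phi\otimes\mathrm{ev})$, where $\mathrm{ev}$ is the pairing of $E$ with $E^*$. This point is the direct sum of $N$ copies of $z$. It lies in $Z'_{N\tau}$ and is fixed by $GL(E)$. By \eqref{eq_tangent}, we have an identification
$$T_{z'}X'\simeq T_zX\otimes\End(E).$$
It respects the three factors of $X'$, and $GL(E)$ acts by conjugation on $\End(E)$.

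Positions add under direct sums. Hence the morphism $x\mapsto x\oplus z\oplus\cdots\oplus z$ maps $Z_\tau$ into $Z'_{N\tau}$. Its differential at $z$ is $v\mapsto v\otimes\pi$, where $\pi$ is a projector of rank one. The conjugates of $\pi$ span $\End(E)$, and $T_{z'}Z'_{N\tau}$ is stable under $GL(E)$. Therefore
$$T_{z'}Z'_{N\tau}\supseteq T_zZ_\tau\otimes\End(E).$$

Tensoring \eqref{eq_diff} with $\End(E)$, we see that the differential of $Z'_{N\tau}\to Y'\times A'$ at $z'$ is surjective, with kernel of dimension at least $N^2h$. The source is smooth by Lemma \ref{Lemma_Z}. So this morphism is smooth at $z'$, of relative dimension at least $N^2h$. Thus $\dim\coker M'\ge N^2h$ on a nonempty open subset of $Y'\times A'$. This condition is closed and $Y'\times A'$ is irreducible, so it holds everywhere.
\end{proof}

\subsection*{Proof of Theorem \ref{Thm_rank}:}
Let $\kappa$ be the dimension of $\ker M(y,a)$ for general $(y,a)$. By Lemma \ref{Lemma_delta}, we have $\delta(y)\le\kappa$ for general $y$.

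Now let $y=(F_j)$ be any point. We have $A'=A\otimes\End(E^*)$, so every element $\widetilde M$ of $\cM_y\otimes\End(E^*)$ comes from some $a'\in A'$. The map $M'((F_j\otimes E),a')$ is the direct sum of $N$ copies of $\widetilde M$. Proposition \ref{Prop_inflate} gives $\dim\coker\widetilde M\ge Nh$. The source and target of $\widetilde M$ are $N$ times as large as those of $M$, so $\dim\ker\widetilde M\ge N\kappa$. Taking $N$ large, Proposition \ref{Prop_nc} and Lemma \ref{Lemma_delta} give $\delta(y)\ge\kappa$. \hfill$\Box$

\subsection*{Proof of Theorem \ref{Thm_sat}:}
Take $r=1$, $W=\C^m$ and $\lambda_{j1}=\lambda_j$. A subspace $K$ in position $k$ then has $f_y(K)=\sum_j\lambda_jk_j-mk_1$. The implications $(i)\Rightarrow(ii)$ and $(iii)\Rightarrow(iv)$ are clear.

For $(ii)\Rightarrow(iii)$, let $s$ be a nonzero invariant section of $L_\lambda^N$, regarded as an invariant function of degree $N$ on the total space of $L_\lambda^{-1}$. Let $k$ be generic. Choose $y$ with $s(y)\neq0$ at which some $K$ has position $k$. Write $V=K\oplus I$, and let $\gamma(u)$ act by $u$ on $K$ and trivially on $I$. For a nonzero vector $v$ of $L_\lambda^{-1}$ over $y$, the vector $u^{-f_y(K)}\gamma(u)v$ has a limit as $u\to0$. If $f_y(K)>0$, this gives $s(v)=\lim s(\gamma(u)v)=0$, a contradiction.

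For $(iv)\Rightarrow(i)$, choose $y$ general and let $k$ be the position of its smallest maximizer. Any subspace in position $k$ at $y$ is a maximizer of the same dimension, so there is only one. Since there are finitely many positions and $y$ is general, $k$ is rigid. Hence $\delta(y)=0$. By Theorem \ref{Thm_rank}, $M(y,a)$ is injective for some $a$. Its source and target both have dimension $mn$. Therefore $\det M(\cdot,a)$ is a nonzero $GL(V)$-invariant section of $L_\lambda$. \hfill$\Box$

\subsection*{Proof of Corollary \ref{Cor_Dem}:}
Take the star-shaped tree whose arms, read from the center, are reduced words for $w_1,\ldots,w_s$. Put the weight $\nu$ at the center and $\eta_h$ at the end of the $h$-th arm. The root lattice condition says that $n$ divides $\sum_j\lambda_jd_j$. The fiber of $Y$ over the standard flag is a product of Bott--Samelson varieties, and the space of sections on the $h$-th factor is $V_{w_h}(N\eta_h)^*$ (see~\cite[Chapter 3]{BrK}). By Frobenius reciprocity, the space in the corollary has dimension $c(d,N\lambda)$. Apply Theorem \ref{Thm_sat}. \hfill$\Box$

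\section{Structure coefficients}

\subsection{Factorization}
Let $k$ be as in Theorem \ref{Thm_fact}. Fix a splitting $V=K\oplus I$ with $\dim K=k_1$, and let $Q\subseteq GL(V)$ be the stabilizer of $K$. Intersecting with $K$ and projecting to $V/K\simeq I$ defines a $Q$-equivariant morphism
$$\operatorname{gr}:Y_k(K)\longrightarrow Y(k)\times Y(d-k).$$
Direct sums give a section $\iota$ of this morphism. Taking determinants in the exact sequences of $F_j\cap K\subseteq F_j$ and $K\subseteq V$ gives a $Q$-equivariant isomorphism
\begin{equation}\label{eq_L}
L_\lambda|_{Y_k(K)}\simeq\operatorname{gr}^*(L_\lambda\boxtimes L_\lambda).
\end{equation}

\subsection*{Proof of Theorem \ref{Thm_fact}:}
We show that the restriction map
$$\iota^*:H^0(Y,L_\lambda)^{GL(V)}\longrightarrow H^0\big(Y(k)\times Y(d-k),L_\lambda\boxtimes L_\lambda\big)^{GL(K)\times GL(I)}$$
is bijective.

Let $\gamma(u)$ scale $K$ as before. Since $\sum_j\lambda_jk_j=mk_1$, it acts trivially on $L_\lambda\boxtimes L_\lambda$. For $y\in Y_k(K)$, we have $\gamma(u)y\to\iota(\operatorname{gr}y)$ as $u\to0$. So under \eqref{eq_L}, every invariant section $s$ equals $\operatorname{gr}^*\iota^*s$ on $Y_k(K)$. The translates of $Y_k(K)$ are dense in $Y$, and hence $\iota^*$ is injective.

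Now let $s'$ be an invariant section of $L_\lambda\boxtimes L_\lambda$. On $\Sigma_k$ we have the vector bundles $K$, $F_j^-=F_j\cap K$ and $F_j^+=F_j+K$. Let $\overline\Sigma$ be the closure of the image of $\Sigma_k$ in the product of $Y$ and the corresponding Grassmannians. By Lemma \ref{Lemma_smooth} and rigidity, $\overline\Sigma$ is irreducible and $\overline\Sigma\to Y$ is projective and birational.

Inclusions are closed conditions. Thus, at every point of $\overline\Sigma$, the $F_j^-$ form a point of the tower in $K$, and the $F_j^+/K$ form a point of the tower in $V/K$. By invariance, $s'$ defines a regular $GL(V)$-invariant section on $\overline\Sigma$ of
$$(\det V)^m\otimes\bigotimes_j\big(\det F_j^-\otimes\det(F_j^+/K)\big)^{-\lambda_j}.$$
The natural maps $F_j/F_j^-\to F_j^+/K$ are defined on all of $\overline\Sigma$ and are isomorphisms on $\Sigma_k$. Since $\lambda_j\ge0$, their transposed determinants map the line bundle above to the pullback of $L_\lambda$. We obtain a regular invariant section of that pullback. As $Y$ is normal, it descends to an invariant section $s$ on $Y$. This section equals $\operatorname{gr}^*s'$ on $Y_k(K)$, so $\iota^*s=s'$. \hfill$\Box$

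\subsection{Schubert coefficients}
Let $E_a=\langle e_1,\ldots,e_a\rangle$ and $E^j=\langle e_j^*,\ldots,e_n^*\rangle$. The space of strictly upper triangular matrices is $\fn=\sum_jE_{j-1}\otimes E^j$. Put $\fn_w=\bigoplus_jD_j(w)\otimes e_j^*$. The Kra\'skiewicz--Pragacz module $\mathcal S_w$ is the $B$-submodule of $\bigotimes_j\bigwedge E_{j-1}$ generated by the line $\bigotimes_j\det D_j(w)$. Let $\rho=(n-1,\ldots,1,0)$. We need two known results.

\begin{prop}\label{Prop_known}
Suppose that $\sum_h\ell(w_h)=\binom n2$, and write $\prod_h\sigma_{w_h}=c[pt]$.
\begin{enumerate}
\item[(i)] $c\neq0$ if and only if $\fn=\bigoplus_hb_h\fn_{w_h}b_h^{-1}$ for some $b_1,\ldots,b_s\in B$.
\item[(ii)] $c=\dim\Hom_B(\mathcal S_{w_1}\otimes\cdots\otimes\mathcal S_{w_s},\C_\rho)$.
\end{enumerate}
\end{prop}

Part $(i)$ is the conormal form of Kleiman's transversality theorem~\cite{Pu,BK}. Part $(ii)$ is due to Watanabe. The character of $\mathcal S_w$ is the Schubert polynomial of $w$, and the tensor product is filtered by such modules~\cite{Wa15}. The displayed space counts the factors of this filtration indexed by the longest element of $S_n$~\cite{Wa16}.

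The next lemma is a form of Magyar's description of Bott--Samelson varieties~\cite{Ma}.

\begin{lemma}\label{Lemma_grid}
There is a tower with $O(sn^2)$ members such that, up to the action of $GL(V)$, its general point has among its members the subspaces $b_hD_j(w_h)$ with $(b_1,\ldots,b_s)\in B^s$ general.
\end{lemma}

\begin{proof}
Start with a complete flag, which we may take to be $E\bull$. For each $w=w_h$, put $F_{a,1}=E_a$ and $F_{0,l}=0$. For $l=2,\ldots,n$, and for $a=1,\ldots,n$ in turn, insert $F_{a,l}$ between $F_{a-1,l}$ and $F_{a,l-1}$. The dimensions are those of the point
$$F^0_{a,l}=\langle e_i\ |\ i\le a,\ w(i)\ge l\rangle.$$
Let $p=w^{-1}(l-1)$. The step $(a,l)$ is a $\mathbb P^1$-bundle if $p<a$ and $w(p)<w(a)$, and is an isomorphism otherwise. So this part of the tower has dimension $\binom n2-\ell(w)$. The $B$-orbit of the flag $(F^0_{n,l})_l$ has the same dimension, and hence the $B$-orbit of $F^0$ is dense. Finally, $D_j(w)=F^0_{j-1,w(j)}$.
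\end{proof}

\subsection*{Proof of Corollary \ref{Cor_Schub}:}
Apply Theorem \ref{Thm_rank} to this tower and the flag $W_i=E^{n+1-i}$, $1\le i\le n-1$, with $U_j=K_{n+1-j}$. It shows that the inequalities of the corollary hold if and only if
\begin{equation}\label{eq_decoupled}
\fn=\bigoplus_{h,j}b_hD_j(w_h)\otimes a_{hj}\qquad\mbox{for some }b_h\in B,\ a_{hj}\in E^j.
\end{equation}
If $c\neq0$, then Proposition \ref{Prop_known}$(i)$ gives \eqref{eq_decoupled} with $a_{hj}=e_j^*\circ b_h^{-1}$.

Conversely, assume \eqref{eq_decoupled}. The maps $E_{j-1}\to\fn$, $v\mapsto v\otimes a_{hj}$, are equivariant when $B$ acts on $\fn$ by left multiplication. For this action $\det\fn\simeq\C_\rho$. Taking exterior products gives a $B$-homomorphism $\bigotimes_h\mathcal S_{w_h}\to\C_\rho$. It is nonzero on the line $\bigotimes_{h,j}\det b_hD_j(w_h)$. By Proposition \ref{Prop_known}$(ii)$, we have $c\neq0$. \hfill$\Box$

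\section{Deciding nonvanishing}

Proposition \ref{Prop_nc} computes $\delta(y)$ at any given rational point. What remains is to find a point at which $\delta$ takes its general value. We do this by changing one coordinate at a time, in the spirit of Geelen's matching algorithm~\cite{Ge}.

\begin{lemma}\label{Lemma_chart}
There is an open immersion $\C^D\to Y$, with $D\le tn^2$, on which every $F_j$ has a basis whose entries are integer polynomials of degree at most $t$. These bases can be evaluated at integer points in polynomial time.
\end{lemma}

\begin{proof}
We construct sets $S_j\subseteq\{1,\ldots,n\}$, increasing along $\preceq$, and bases $(v^j_l)_{l\in S_j}$ of $F_j$ with $v^j_l\in e_l+\langle e_{l+1},\ldots,e_n\rangle$. Take the empty basis for $F_0$ and the standard basis for $F_1$. Given $p=p_j$ and $q=q_j$, the vectors $v^q_l$ with $l\in S_q\setminus S_p$ form a basis of $F_q/F_p$. Let $S_j$ consist of $S_p$ and the $d_j-d_p$ smallest elements of $S_q\setminus S_p$. Put $v^j_l=v^p_l$ for $l\in S_p$, and
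$$v^j_l=v^q_l+\sum_{l'\in S_q\setminus S_j}x_{jll'}\,v^q_{l'}\qquad\mbox{for }l\in S_j\setminus S_p.$$
The $x_{jll'}$ are coordinates on a standard chart of the Grassmann bundle. Each step raises the degree by at most one.
\end{proof}

We refine $\delta$ so that it detects every change of position. Let $R=nr(t+1)$, $\beta=R+1$ and $\alpha=\beta nr+R+1$. Define
$$\hat f_y(K\bull):=\alpha f_y(K\bull)-\beta\sum_i\dim K_i+\sum_{j,i}\dim(F_j\cap K_i),$$
and let $\hat\delta(y)$ be its maximum. The last sum lies between $0$ and $R$. Therefore $\hat f_y$ has exactly one maximizer, namely the smallest maximizer of $f_y$. Moreover, $\hat f_y$ is again of the form \eqref{eq_f}, with coefficients of polynomial size. So $\hat\delta(y)$ is polynomially bounded and computable in polynomial time.

\begin{prop}\label{Prop_descent}
Suppose that $y\in\C^D$ minimizes $\hat\delta$ on each of the $D$ coordinate lines through $y$. Then $\delta(y)$ is the value of $\delta$ at a general point of $Y$.
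\end{prop}

\begin{proof}
Let $K\bull$ be the maximizer of $\hat f_y$, and let $\tau$ be its position. Let $y(u)$ be a coordinate line with $y(0)=y$. By semicontinuity, $\hat\delta(y(u))=\hat\delta(y)$ for $u$ in an open neighborhood $U$ of $0$. The pairs $(u,K'\bull)$ with $u\in U$ and $\hat f_{y(u)}(K'\bull)\ge\hat\delta(y)$ form a variety which maps properly and bijectively onto $U$. Since $U$ is a smooth complex curve, this map is an isomorphism. Thus the maximizer $K\bull(u)$ is a regular function of $u$, and its dimensions are constant.

For $u$ near $0$, we have $\dim F_j(u)\cap K_i(u)\le\tau_{ji}$. Each of these dimensions occurs in $\hat f$ with a positive coefficient, and the value of $\hat f$ is constant. Hence all these inequalities are equalities, and $(y(u),K\bull(u))$ is a curve in $\Sigma_\tau$.

It follows that the image of the differential of $\Sigma_\tau\to Y$ at $(y,K\bull)$ contains every coordinate direction. By Lemma \ref{Lemma_smooth}, the source is smooth, so the map is dominant. A general point therefore has a chain in position $\tau$, and the general value of $\delta$ is at least $f_y(K\bull)=\delta(y)$. The opposite inequality follows from semicontinuity.
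\end{proof}

\subsection*{Proof of Theorem \ref{Thm_alg}$(i)$:}
Let $e$ bound the size of the matrices which define $\hat\delta$, and put $T=e^2t$. On a coordinate line, Proposition \ref{Prop_nc} with $N=e$ gives a nonzero minor, of degree at most $T$, outside whose zeros $\hat\delta$ takes its minimum value on that line. So this minimum is attained when the varying coordinate is one of $0,1,\ldots,T$.

Start at the origin of $\C^D$. As long as replacing one coordinate by an element of $\{0,\ldots,T\}$ lowers $\hat\delta$, make such a replacement. Since $\hat\delta$ is a polynomially bounded nonnegative integer, there are polynomially many replacements. All coordinates stay between $0$ and $T$. The final point satisfies the hypothesis of Proposition \ref{Prop_descent}, and we return the value of $\delta$ there. \hfill$\Box$

\subsection*{Proof of Theorem \ref{Thm_alg}$(ii)$:}
Let $V$ be the vector representation of $G$, with its split bilinear form. At a vertex $v$, let $\ell_{v,1}\ge\cdots\ge\ell_{v,n}$ be the eigenvalues on $V$ of twice the given weight, written in standard coordinates. They are integers, symmetric about $0$. The Borel subgroup at $v$ gives a self-dual complete flag $F_{v,\bullet}$. In type D we choose its middle term according to the sign of the last coordinate of the weight. Define
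$$f_y(K):=\sum_v\sum_{i=1}^n\ell_{v,i}\dim\big((K\cap F_{v,i})/(K\cap F_{v,i-1})\big).$$
Summation by parts puts this function in the form \eqref{eq_f} with $r=1$. Lemmas \ref{Lemma_min} and \ref{Lemma_delta} hold for any family of configurations, so they apply here.

By the Hilbert--Mumford criterion, some power of $L$ has a nonzero invariant section if and only if, for general $y$, we have $f_y(K)\le0$ for all isotropic $K$. Self-duality gives $f_y(K^\perp)=f_y(K)$ for every subspace $K$. Hence the smallest maximizer is contained in its orthogonal complement, and so is isotropic. The criterion therefore says that the general value of $\delta$ is $0$.

It remains to replace Lemmas \ref{Lemma_smooth} and \ref{Lemma_chart}. Let $\Sigma_\tau$ consist of the pairs $(y,K)$ of position $\tau$ with $K$ in a fixed $G$-orbit of isotropic subspaces. The position $\tau$ records the relative position of the parabolic $\operatorname{Stab}(K)$ to every Borel subgroup of the tree. Choose a root vertex, where this condition defines an orbit of $\operatorname{Stab}(K)$. Each further edge contributes a bundle whose fiber is $\mathbb P^1$, $\mathbb A^1$ or a point. So $\Sigma_\tau$ is smooth.

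For the chart, write the Borel subgroup at $v$ as $g_vBg_v^{-1}$. At the root, let $g_v$ range over the product of the negative root subgroups. Along an edge labelled by a simple root, multiply on the right by the corresponding negative root subgroup. Each coordinate then appears in the flags with degree at most $2$.

The maximizers in the proof of Proposition \ref{Prop_descent} are isotropic and vary regularly, so they stay in one $G$-orbit. That proof and the proof of part $(i)$ now apply without further change. \hfill$\Box$

\begin{thebibliography}{99}

\bibitem{Be} P.~Belkale, \emph{Geometric proofs of Horn and saturation conjectures}, J. Algebraic Geom. \textbf{15} (2006).

\bibitem{BK} P.~Belkale and S.~Kumar, \emph{Eigenvalue problem and a new product in cohomology of flag varieties}, Invent. Math. \textbf{166} (2006).

\bibitem{BrK} M.~Brion and S.~Kumar, \emph{Frobenius splitting methods in geometry and representation theory}, Birkh\"auser, 2005.

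\bibitem{Ch} C.~Chindris, \emph{Orbit semigroups and the representation type of quivers}, J. Pure Appl. Algebra \textbf{213} (2009).

\bibitem{Rule} \emph{A combinatorial rule for Schubert multiplication}, arXiv:2612.22673.

\bibitem{CB} W.~Crawley-Boevey, \emph{On homomorphisms from a fixed representation to a general representation of a quiver}, Trans. Amer. Math. Soc. \textbf{348} (1996).

\bibitem{DM} H.~Derksen and V.~Makam, \emph{Polynomial degree bounds for matrix semi-invariants}, Adv. Math. \textbf{310} (2017).

\bibitem{DW00} H.~Derksen and J.~Weyman, \emph{Semi-invariants of quivers and saturation for Littlewood--Richardson coefficients}, J. Amer. Math. Soc. \textbf{13} (2000).

\bibitem{DW11} H.~Derksen and J.~Weyman, \emph{The combinatorics of quiver representations}, Ann. Inst. Fourier \textbf{61} (2011).

\bibitem{Ge} J.~Geelen, \emph{An algebraic matching algorithm}, Combinatorica \textbf{20} (2000).

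\bibitem{HY} R.~Hodges and H.~Yin, \emph{The weight of three flags}, arXiv:2612.45309.

\bibitem{IQS} G.~Ivanyos, Y.~Qiao and K.~V.~Subrahmanyam, \emph{Constructive non-commutative rank computation is in deterministic polynomial time}, Comput. Complexity \textbf{27} (2018).

\bibitem{KR} D.~Kelly and I.~Rival, \emph{Crowns, fences, and dismantlable lattices}, Canad. J. Math. \textbf{26} (1974).

\bibitem{KTT} R.~King, C.~Tollu and F.~Toumazet, \emph{Factorisation of Littlewood--Richardson coefficients}, J. Combin. Theory Ser. A \textbf{116} (2009).

\bibitem{Kly} A.~Klyachko, \emph{Stable bundles, representation theory and Hermitian operators}, Selecta Math. \textbf{4} (1998).

\bibitem{KT} A.~Knutson and T.~Tao, \emph{The honeycomb model of $GL_n(\C)$ tensor products I}, J. Amer. Math. Soc. \textbf{12} (1999).

\bibitem{KRV} M.~S.~Kushwaha, K.~N.~Raghavan and S.~Viswanath, \emph{The saturation problem for refined Littlewood--Richardson coefficients}, S\'em. Lothar. Combin. \textbf{85B} (2021).

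\bibitem{Ma} P.~Magyar, \emph{Schubert polynomials and Bott--Samelson varieties}, Comment. Math. Helv. \textbf{73} (1998).

\bibitem{OAI} OpenAI, \emph{Tensor saturation for even spin groups}, preprint, 2026.

\bibitem{PR} I.~Pak and C.~Robichaux, \emph{Vanishing of Schubert coefficients in probabilistic polynomial time}, preprint, 2025.

\bibitem{Pu} K.~Purbhoo, \emph{Vanishing and nonvanishing criteria in Schubert calculus}, Int. Math. Res. Not. (2006).

\bibitem{Ri} E.~Richmond, \emph{A partial Horn recursion in the cohomology of flag varieties}, J. Algebraic Combin. \textbf{30} (2009).

\bibitem{Ro} M.~Roth, \emph{Reduction rules for Littlewood--Richardson coefficients}, Int. Math. Res. Not. (2011).

\bibitem{Sch} A.~Schofield, \emph{General representations of quivers}, Proc. London Math. Soc. \textbf{65} (1992).

\bibitem{Wa15} M.~Watanabe, \emph{Tensor product of Kra\'skiewicz and Pragacz modules}, J. Algebra \textbf{443} (2015).

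\bibitem{Wa16} M.~Watanabe, \emph{An approach toward Schubert positivities of polynomials using Kra\'skiewicz--Pragacz modules}, European J. Combin. \textbf{58} (2016).

\end{thebibliography}

\end{document}
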